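\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ob}{\Omega_{mean}}
\newcommand{\ep}{\varepsilon}
\newtheorem{df}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{assume}{Assumption}[section]
\numberwithin{equation}{section}
\begin{document}

\title{Bursting of a point vortex and non-uniqueness of solutions to the two-dimensional Navier-Stokes equations with scale invariant initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the unforced Navier-Stokes equations in the plane have uncountably many mild solutions for certain initial velocities that are exactly homogeneous of degree $-1$ and analytic outside the origin. Such a velocity is obtained from a point vortex of any sufficiently large circulation $\Gamma$ by a perturbation that is exponentially small in a power of $\Gamma$. The solutions are smooth for positive times, bounded in the scale critical norms, and discretely self-similar, but they are not self-similar. The proof uses neither an unstable eigenvalue nor computer assistance. The initial vortex splits into five viscous vortices, and their slow loss of circulation is compensated by the mean flux of three small waves.
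\end{abstract}

\noindent {\bf Mathematics Subject Classification (2020): 35A02, 35C06, 35Q30, 76D05, 76D17}

\section{Introduction}\label{sec.intro}

The subject of this paper is the Cauchy problem for the Navier-Stokes equations in the plane, with no external force:
\begin{align}\label{eq.ns}
\begin{split}
&\partial_t u-\Delta u+u\cdot\nabla u+\nabla p=0\,,\quad \nabla\cdot u=0\,,\qquad t>0,~x\in\R^2\,,\\
&u|_{t=0}=u_0\,.
\end{split}
\end{align}
The unknowns are the velocity $u$ and the pressure $p$. We identify $\R^2$ with $\C$ and write $x^\bot=ix$, $\theta=\arg x$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $\nabla^\bot=(\partial_2,-\partial_1)$. The vorticity $\omega=\partial_1u_2-\partial_2u_1$ determines the velocity through
\begin{align*}
K[\omega](x)=\frac{i}{2\pi}\int_{\R^2}\frac{\omega(x')}{\bar x-\bar x'}\,dx'\,.
\end{align*}

If $u$ is a solution, then so is $u_\lambda(t,x)=\lambda u(\lambda^2t,\lambda x)$. The divergence free data that are fixed by this scaling are
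\begin{align}\label{data}
u_0(x)=\frac{\Gamma}{2\pi}\frac{x^\bot}{|x|^2}+f(\theta)\frac{x}{|x|^2}\,,\qquad \int_0^{2\pi}f\,d\theta=0\,.
\end{align}
For bounded $f$ they belong to $L^{2,\infty}(\R^2)$, and they miss the energy class, where solutions are unique, only by a logarithm. Well-posedness is known for them in two cases. The first is that $\Gamma$ and $f$ are small; see Koch and Tataru \cite{KT}. The second is $f=0$, where the initial vorticity is a Dirac mass. In that case Gallay and Wayne \cite{GW} proved, for every $\Gamma$, that the Oseen vortex is the only solution whose vorticity is bounded in $L^1$. Gallagher and Gallay \cite{GG} extended the uniqueness to all finite measures.

Jia and {\v S}ver{\'a}k \cite{JS} proposed that large scale invariant data lose uniqueness through the instability of a self-similar solution. Albritton, Bru{\'e}, and Colombo \cite{ABC} realized this mechanism in three dimensions with a force, and Aoki and Maekawa \cite{AM} realized it in the two-dimensional half space with the noslip condition. In both works an unstable profile is chosen first, and the force is its residual. For the unforced equations in three dimensions there are now the computer-assisted proof of Hou, Wang, and Yang \cite{HWY} and the cascade construction of Hou, Qin, Song, and Zhang \cite{HQSZ}; see also \cite{CIJP}. Coiculescu and Palasek \cite{CP} obtained non-uniqueness for lacunary data in $BMO^{-1}$, which are not scale invariant. For the planar data \eqref{data} of arbitrary size, self-similar solutions were constructed by Albritton, Guillod, Korobkov, and Ren \cite{AGKR} and by Gui, Liu, and Xie \cite{GLX}, and \cite{AGKR} gives numerical evidence of non-uniqueness. As far as we know, no proof of non-uniqueness has been given for \eqref{data}. The one explicit large solution, the Oseen vortex, is stable for every $\Gamma$; see \cite{GW,BC}.

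The aim of this paper is to prove non-uniqueness for data of the form \eqref{data}. We find it extremely close to the case $f=0$, by a mechanism different from linear instability.

The building block is an expanding system of point vortices. Consider distinct points $z_0,\dots,z_4$ in $\{|z|<\frac32\}$ and nonzero circulations $\Gamma_0,\dots,\Gamma_4$ with
\begin{align*}
z_0=0\,,\qquad z_{j+2}=-z_j\,,\quad \Gamma_{j+2}=\Gamma_j\quad(j=1,2)\,,\qquad \sum_{j=0}^4\Gamma_j=\pi\,.
\end{align*}
Set $\kappa=\frac12+i$ and
\begin{align*}
B(z)=\sum_{j=0}^4\frac{i\Gamma_j}{2\pi(\bar z-\bar z_j)}-\kappa z\,,\qquad F_j=\sum_{l\neq j}\frac{i\Gamma_l}{2\pi(\bar z_j-\bar z_l)}-\kappa z_j\,.
\end{align*}
Note that $F_0=0$. If also $F_1=F_2=0$, then the points $t^\kappa z_j$ solve the point vortex system, and they emerge from a single vortex at $t=0$. The field $B$ is the fluid velocity seen from the frame that expands and rotates with them. An orbit of $B$ that comes from infinity has a phase $\theta_\infty\in\R/2\pi\Z$, defined as the backward limit of $\theta-2\log|z|$. Each phase belongs to exactly one orbit.

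\begin{assume}\label{assume}{\rm There is a smooth family of such configurations, parametrized by $q$ near a point $q_*\in\R^4$, with the following properties. We write $B_q$ for the field $B$, and $B_*=B_{q_*}$.

\noindent (i) The map $F=(F_1,F_2)$, with values in $\C^2$, vanishes at $q_*$ and has an invertible derivative there.

\noindent (ii) The moment $Q_*=\sum_j\Gamma_jz_j^2$ at $q_*$ is not zero.

\noindent (iii) $B_*$ has finitely many zeros, and all of them are hyperbolic saddles.

\noindent (iv) Let $I_j$ be the set of phases of the orbits of $B_*$ that converge to $z_j$ or $-z_j$. Then the numbers $c_j=\frac1{2\pi}\int_{I_j}e^{-2i\theta}d\theta$, $j=1,2$, are linearly independent over $\R$.}
\end{assume}

\begin{thm}\label{thm.example} There is a family of configurations that satisfies Assumption \ref{assume}.
\end{thm}

Self-similar point vortex motions are classical; see Novikov and Sedov \cite{NS}. Grotto and Pappalettera \cite{GP} used them for non-uniqueness of the Euler equations. What we need in addition is the information (iii) and (iv) on the fluid between the vortices.

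\begin{df}\label{def.mild} We call $u\in C((0,\infty);L^4(\R^2)^2)$ a mild solution of \eqref{eq.ns} if $\sup_{t>0}(\|u(t)\|_{L^{2,\infty}}+t^{1/4}\|u(t)\|_{L^4})<\infty$ and
\begin{align*}
u(t)=e^{t\Delta}u_0-\int_0^te^{(t-s)\Delta}\mathbb{P}\nabla\cdot(u\otimes u)(s)\,ds\,,\qquad t>0\,,
\end{align*}
where $\mathbb{P}$ is the Helmholtz projection.
\end{df}

Our main theorem reads as follows.

\begin{thm}\label{thm.main} For every sufficiently large $\Gamma$ there are an integer $M\leq\Gamma^6$ and a function
\begin{align*}
f(\theta)=\sum_{l=1}^3f_l\sin(lM\theta)\,,\qquad |f_l|\leq\exp(-\Gamma^{1/60})\,,
\end{align*}
such that \eqref{eq.ns} with the datum \eqref{data} has uncountably many mild solutions. More precisely, there is a mild solution $u$, smooth for $t>0$, such that
\begin{align*}
|u(t,x)|\leq\frac{C_\Gamma}{|x|+\sqrt t}\,,\qquad \lim_{t\to0}u(t)=u_0\quad\text{locally uniformly in }\R^2\setminus\{0\}\,,
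\end{align*}
and such that $u_\lambda=u$ if and only if $\log\lambda\in\frac\pi2\Z$. Hence the functions $u_\lambda$, $1\leq\lambda<e^{\pi/2}$, are distinct mild solutions with the same datum.
\end{thm}

\begin{rem}{\rm (1) Every $C^k$ norm of $f$ tends to zero faster than any power of $1/\Gamma$. Thus the uniqueness theorems of \cite{GW,GG} do not survive perturbations of the velocity that are polynomially small in $L^{2,\infty}$.

\noindent (2) By \cite{AGKR,GLX} the same datum also has a self-similar solution, which is none of the $u_\lambda$. We do not decide whether one datum can have two exactly self-similar solutions, as is observed numerically in \cite{AGKR}. We also do not treat boundaries.}
\end{rem}

For the proof we normalize the circulation to $\pi$, so that the viscosity becomes $\nu=\pi/\Gamma$, and we use the rotating self-similar variables
\begin{align}\label{variables}
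\omega(t,x)=\frac1t\,\Omega(\log t,t^{-\kappa}x)\,.
\end{align}
The vorticity equation then takes the form
\begin{align}\label{eq.Omega}
\partial_\tau\Omega+\nabla\cdot\big((K[\Omega]-\kappa z)\Omega\big)=\nu\Delta\Omega\,,\qquad \tau\in\R,~z\in\R^2\,.
\end{align}
Theorem \ref{thm.main} is a consequence of Theorem \ref{thm.example} and the next result.

\begin{thm}\label{thm.periodic} Let Assumption \ref{assume} hold, let $\nu>0$ be small enough, and let $M$ be the least even integer with $M\geq\nu^{-6}$. Then \eqref{eq.Omega} has a smooth solution, even in $z$ and $\frac{2\pi}M$-periodic in $\tau$, such that $\langle z\rangle K[\Omega]$ is bounded and
\begin{align}\label{far}
K[\Omega](\tau,z)=\frac{z^\bot}{2|z|^2}+\sum_{l=1}^3a_l\sin\big(lM(\theta+\tau)\big)\frac{z}{|z|^2}+o(|z|^{-1})
\end{align}
as $|z|\to\infty$, uniformly in $\tau$, with $|a_l|\leq\exp(-\nu^{-1/55})$. As $\nu\to0$, $\Omega(\tau)$ converges in distributions, uniformly in $\tau$, to the measure $\sum_j\Gamma_j\delta_{z_j}$ of the configuration $q_*$.
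\end{thm}

In particular, the bursting of a point vortex is a vanishing viscosity limit of unforced solutions.

Let us explain the idea. We put a viscous core of radius $\sqrt\nu$ at each $z_j$. The cores are treated as in the theory of interacting vortices of Gallay \cite{G} and of asymmetric Burgers vortices of Maekawa \cite{M}, with the resolvent estimate of Li, Wei, and Zhang \cite{LWZ}. They are coupled to an outer problem, as in the gluing method of \cite{DPMW}. By \cite{GW} the cores alone cannot form a stationary solution of \eqref{eq.Omega}. The obstruction is that diffusion moves vorticity from one core to another. The rate is smaller than any power of $\nu$, but a stationary solution requires two net fluxes to vanish exactly.

The tail $f$ of the datum is carried toward the cores and could supply the missing flux. It does not do so at first order, because it rotates in the variable $z$ and its flux has zero mean in time. We therefore use the second order. A tail of angular frequency $m$ is damped by viscosity at $|z|\sim m\sqrt\nu$, far from the vortices. While it decays, it is strained by their quadrupole field, so its Reynolds stress acquires a component that turns together with the vortices. The resulting mean flux is only polynomially small relative to the square of the amplitude, and its direction turns with $\log m$. Three frequencies are then enough to cancel any leakage. The use of a decaying wave to force a slower flow is also central in \cite{CP}.

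Section \ref{sec.pre} collects the estimates for the cores and the mean flow. In Section \ref{sec.mean} we solve the stationary outer problem and describe the flux into each core. In Section \ref{sec.osc} we construct the waves and compute their flux. Theorems \ref{thm.periodic} and \ref{thm.main} are proved in Section \ref{sec.nonlinear}, and Theorem \ref{thm.example} in Section \ref{sec.example}. Two elementary computations are placed in the appendix.

\section{Preliminaries}\label{sec.pre}

\subsection{Estimates for the Biot-Savart formula}

Let $G(\xi)=\frac1{4\pi}e^{-|\xi|^2/4}$. We use the Hilbert spaces with the norms
\begin{align*}
\|w\|_{L^2_G}&=\|G^{-1/2}w\|_{L^2}\,,& \|w\|_{H^1_G}^2&=\|\langle\xi\rangle w\|_{L^2_G}^2+\|\nabla w\|_{L^2_G}^2\,,\\
\|w\|_{L^2(2)}&=\|\langle z\rangle^2w\|_{L^2}\,,& \|w\|_{H^1(2)}^2&=\|w\|_{L^2(2)}^2+\|\nabla w\|_{L^2(2)}^2\,.
\end{align*}
We call $w\in L^2_G$ {\it centered} if $\int w=0$ and $\int\xi w=0$.

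\begin{lem}\label{lem.bs} The operator $K$ is compact from $H^1(2)$ to $L^\infty$, and
\begin{align*}
\langle z\rangle|K[w](z)|+1_{\{|z|\geq1\}}|z|^{5/4}\Big|K[w](z)-\frac{i}{2\pi\bar z}\int w\Big|\leq C\|w\|_{H^1(2)}\,.
\end{align*}
If $w\in H^1_G$ is centered, then $|K[w](\xi)|\leq C\langle\xi\rangle^{-3}\|w\|_{H^1_G}$.
\end{lem}

See Appendix \ref{app.bs} for the proof.

\subsection{Estimates for the linearization at the Oseen vortex}

Set $L=\Delta+\frac\xi2\cdot\nabla+1$ and $\Lambda w=K[G]\cdot\nabla w+K[w]\cdot\nabla G$. In $L^2_G$ the operator $L$ is self-adjoint and $\Lambda$ is skew-symmetric. Moreover, $\|w\|_{H^1_G}^2\leq C\langle-Lw,w\rangle_{L^2_G}$ whenever $\int w=0$; see \cite{GW}. The kernel of $\Lambda$ is spanned by the radial functions and $\partial_1G,\partial_2G$. Let $P_0$ be the angular average and let $P_\bot$ be the orthogonal projection onto $(\ker\Lambda)^\bot$. Both commute with $L$ and $\Lambda$, and $w=P_0w+P_\bot w$ if $w$ is centered.

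\begin{lem}\label{lem.oseen} {\rm (i)} Let $|\alpha|$ be large and let $g\in L^2_G$ be centered. Then $(L-\alpha\Lambda)w=g$ has a unique centered solution, and
\begin{align*}
\|P_0w\|_{H^1_G}\leq C\|P_0g\|_{L^2_G}\,,\qquad \|P_\bot w\|_{H^1_G}\leq C|\alpha|^{-1/6}\|P_\bot g\|_{L^2_G}\,.
\end{align*}
{\rm (ii)} Let $H$ be a homogeneous harmonic polynomial of degree $n\geq2$. There is a unique $v=\Lambda^{-1}(\nabla^\bot H\cdot\nabla G)$ in the angular modes $\pm n$ such that $\Lambda v=\nabla^\bot H\cdot\nabla G$ and such that $v/G$ is smooth, with derivatives of polynomial growth.
\end{lem}

\begin{proof} By \cite[Theorem 1.1]{LWZ}, the inverse of $L-\alpha\Lambda$ on $(\ker\Lambda)^\bot$ has norm at most $C|\alpha|^{-1/3}$. Combining this with $\langle Lw,w\rangle_{L^2_G}=\langle g,w\rangle_{L^2_G}$, applied to the two components separately, gives (i). Assertion (ii) is a case of \cite[Lemma 2]{G}.
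\end{proof}

\subsection{Estimates for the mean flow}

From now until the end of Section \ref{sec.nonlinear}, Assumption \ref{assume} holds and $\nu$ is small. We set
\begin{align*}
R=\nu^{-1/100}\,,\qquad \ep=e^{-R^2/100}\,,\qquad \xi_j=\frac{z-z_j}{\sqrt\nu}\,.
\end{align*}
Note that $\ep$ is smaller than any power of $\nu$. A mean vorticity is called {\it admissible} if it has the form
\begin{align}\label{admissible}
\Ob=\sum_{j=0}^4\Omega_j+\Omega_e\,,\qquad \Omega_j(z)=\alpha_j(G+w_j)(\xi_j)\,,
\end{align}
where the following conditions hold.
\begin{itemize}
\item The configuration $(z_j,\Gamma_j)$ belongs to a parameter $q$ with $|q-q_*|\leq\nu$.
\item $\Omega_e$ is even, and $\|\Omega_e\|_{H^1(2)}\leq\ep$.
\item $\alpha_j=\Gamma_j/\nu$ for $j\neq0$, and $\alpha_0=(\Gamma_0-\int\Omega_e)/\nu$.
\item The $w_j$ are centered and $\|w_j\|_{H^1_G}\leq2\nu R^2$. Moreover, $w_0$ is even and $w_{j+2}(\xi)=w_j(-\xi)$ for $j=1,2$.
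\end{itemize}
Then $\Ob$ is even and $\int\Ob=\pi$. All constants $c,C>0$ and all terms $o(1)$, as $\nu\to0$, are uniform over the admissible class. We put
\begin{align*}
b=K[\Ob]-\kappa z\,,\qquad \A=\nu\Delta+b\cdot\nabla\,,\qquad \A^*w=\nu\Delta w-\nabla\cdot(bw)\,,
\end{align*}
so that $\nabla\cdot b=-1$. By Lemma \ref{lem.bs} and the Gaussian decay of the cores,
\begin{align}\label{est.mean.1}
|K[\Ob]|\leq C\nu^{-1/2}\,,\quad \|\nabla\Ob\|_{L^2(2)}\leq C\nu^{-1}\,,\quad \|1_{\{|z|\geq2\}}\nabla\Ob\|_{L^2(2)}\leq2\ep\,,
\end{align}
and $|K[\Omega_e]|\leq C\ep\langle z\rangle^{-1}$. We also have
\begin{align}\label{est.mean.2}
\Big|K[\Omega_j]-\frac{i\Gamma_j}{2\pi(\bar z-\bar z_j)}\Big|\leq\frac{C\nu^2R^2}{|z-z_j|^3}+\ep^{1/2}\qquad\text{if }|\xi_j|\geq\frac R{20}\,.
\end{align}
The moments $Q_n=\sum_j\int z^n\Omega_j\,dz$ are bounded for each $n$ and vanish for odd $n$, and $Q_2=Q_*+o(1)$. For every $N$ and for $|z|\geq2$,
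\begin{align}\label{est.mean.3}
K[\Ob]=\sum_{n\leq N}\frac{i\bar Q_n}{2\pi\bar z^{n+1}}+O(|z|^{-N-2})+O(\ep|z|^{-1})\,;
\end{align}
see Appendix \ref{app.bs}.

\section{Linear analysis for the mean part}\label{sec.mean}

Let $D_j=\{|\xi_j|<R/10\}$ and $k=\sum_j1_{D_j}$. We study the equation
\begin{align}\label{eq.outer}
kw-\A^*w=s\,,
\end{align}
in which vorticity is absorbed near the cores. The absorbed part will later be handed to the equations for $w_j$. The estimates rest on a Lyapunov function.

\begin{lem}\label{lem.lyap} There are $\delta>0$ and smooth functions $\tilde\Phi_j$ on $\{|z-z_j|\leq3\delta\}$ with
\begin{align}\label{barrier}
c|z-z_j|^2\leq\tilde\Phi_j\leq C(|z-z_j|^2+\nu R^2)\,,\qquad (k-\A)\tilde\Phi_j\geq\nu\,.
\end{align}
There is also a smooth function $V$ on $\R^2$, affine in $\log|z|$ for large $|z|$, with
\begin{align}\label{lyap}
1\leq V\leq C\log(2+|z|)\,,\qquad (k-\A)V\geq c\nu\,.
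\end{align}
\end{lem}

\begin{proof} {\it Near a vortex.} Write
\begin{align*}
B_q=\nabla^\bot\Big(-\frac{\Gamma_j}{2\pi}\log|z-z_j|+h_j\Big)-\frac{z-z_j}2\,,
\end{align*}
where $h_j$ is smooth and $h_j(z_j)=0$. The function $\Phi_j=|z-z_j|^2e^{-4\pi h_j/\Gamma_j}$ is a function of the stream function above. Hence
\begin{align}\label{attract}
B_q\cdot\nabla\Phi_j=-\tfrac12(z-z_j)\cdot\nabla\Phi_j=-\big(1+O(|z-z_j|)\big)\Phi_j\,.
\end{align}
By \eqref{est.mean.2} we have $|b-B_q|=o(1)|z-z_j|$ for $R\sqrt\nu/20\leq|z-z_j|\leq3\delta$. In this region, therefore, $b\cdot\nabla\Phi_j\leq-\frac12\Phi_j$ if $\delta$ is small.

Let $\beta\geq\frac13$ be smooth and nondecreasing, constant on $[0,\frac13]$, and equal to the identity on $[\frac12,\infty)$. Put $\tilde\Phi_j=r_0^2\beta(\Phi_j/r_0^2)$ with $r_0=R\sqrt\nu/10$. Then $b\cdot\nabla\tilde\Phi_j\leq0$ and $\nu\Delta\tilde\Phi_j=O(\nu)$. In $D_j$ we have $k\tilde\Phi_j\geq r_0^2/3$, and outside $D_j$ we have $-b\cdot\nabla\tilde\Phi_j\geq r_0^2/4$. Since $r_0^2\gg\nu$, this proves \eqref{barrier}.

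{\it The flow of $B_*$.} By \eqref{attract} each vortex attracts the nearby orbits, while infinity repels them. After multiplying $B_*$ by a positive function that vanishes fast enough at these points, we obtain a smooth flow on the sphere with finitely many equilibria.

No Jordan curve in the plane consists of orbits of $B_*$. Indeed, the flux of $B_*$ through such a curve would be zero, whereas it equals minus the enclosed area, because $\nabla\cdot B_*=-1$ and point vortices carry no flux. By the Poincar\'e-Bendixson theorem every orbit therefore joins two equilibria, and there are no cycles of equilibria. Thus the chain recurrent set consists of the equilibria.

By the smooth form of Conley's theorem \cite{Co,FKLZ}, a smooth flow on a compact manifold has a smooth function whose derivative along the flow is negative outside the chain recurrent set. We flatten this function near its local minima at the vortices and near its maximum at infinity. The result is a smooth function $V_0$, constant near these points, with $B_*\cdot\nabla V_0\leq0$. The inequality is strict at all points, except the saddles, that have $|z|\leq1/\delta$ and distance at least $\delta$ from the vortices.

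{\it Near a saddle $S$.} Let $x_S$ be a smooth function that vanishes on the local stable manifold and has $\nabla x_S\neq0$. Then $B_*\cdot\nabla x_S=\lambda_S(z)x_S$ with $\lambda_S\geq c$ near $S$. Away from the vortices, $b-B_*=O(\nu)$ on bounded sets. With $\psi(Y)=(1+Y^2)^{1/2}$ and $Y=x_S/\sqrt\nu$ we obtain
\begin{align*}
\A\big(\nu\psi(Y)\big)=\nu\big(\psi''|\nabla x_S|^2+\lambda_SY\psi'+O(\sqrt\nu)\big)\geq c\nu\,.
\end{align*}

{\it Conclusion.} Take fixed cut-offs $\chi_j,\chi_\infty,\chi_S$ with disjoint supports. They equal $1$ within distance $\delta$ of the vortices, on $\{|z|\geq1/\delta\}$, and near the saddles, respectively. Set
\begin{align*}
V=C_1+V_0+\delta_1\Big(\sum_j\chi_j\tilde\Phi_j+\chi_\infty\log|z|\Big)-C_0\sum_S\chi_S\,\nu\psi(x_S/\sqrt\nu)\,.
\end{align*}
We have $\A V_0\leq B_*\cdot\nabla V_0+C\nu$, and $\A V_0=0$ where $V_0$ is constant. Where $\chi_j=1$ we use \eqref{barrier}, together with $\A\tilde\Phi_j\leq-c$ on the support of $\nabla V_0$. Where $\chi_\infty=1$ we use $\A\log|z|\leq-\frac14$. Where $\chi_S=1$ we take $C_0$ large. On the remaining compact set $B_*\cdot\nabla V_0\leq-c$, and this dominates the other terms if $\delta_1$ and $\nu$ are small. Taking $C_1$ large gives \eqref{lyap}.
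\end{proof}

\begin{prop}\label{prop.outer} For $s\in L^2(2)$, equation \eqref{eq.outer} has a unique solution $w\in H^1(2)$. It satisfies $\|w\|_{H^1(2)}\leq C\nu^{-3}\|s\|_{L^2(2)}$ and $\int kw=\int s$. Moreover, there are functions $\varphi_1,\varphi_2$ with values in $[0,1]$, independent of $s$, such that
\begin{align}\label{flux}
\int_{D_j\cup D_{j+2}}w\,dz=\int_{\R^2}s\varphi_j\,dz\,,\qquad j=1,2\,.
\end{align}
\end{prop}

\begin{proof} The drift contributes the coefficient $-\frac12-2\langle z\rangle^{-2}z\cdot b$ to the weighted energy identity, and this tends to $\frac12$ at infinity. Hence there is a fixed disc $\mathcal B\supset\{|z|\leq2\}$ such that
\begin{align}\label{energy}
\Re\langle-\A^*w,w\rangle_{L^2(2)}\geq\nu\|\nabla w\|_{L^2(2)}^2+\tfrac14\|w\|_{L^2(2)}^2-C\nu^{-1/2}\|w\|_{L^2(\mathcal B)}^2\,.
\end{align}
Here and below, integrations by parts are justified with cut-offs $\chi(|z|/r)$, $r\to\infty$, since $b\cdot\nabla\chi(|z|/r)$ is bounded. Solving in large discs and passing to the limit, we see from \eqref{energy} that $k-\A^*+C\nu^{-1/2}1_{\mathcal B}$ is invertible. Thus $k-\A^*$ is a Fredholm operator of index zero.

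Kato's inequality gives $(k-\A^*)|w|\leq|s|$. Testing with $V$, we obtain
\begin{align*}
c\nu\|w\|_{L^1}\leq\int|s|V\leq C\|s\|_{L^2(2)}\,.
\end{align*}
This proves injectivity. Together with \eqref{energy} and Nash's inequality $\|w\|_{L^2}^2\leq C\|w\|_{L^1}\|\nabla w\|_{L^2}$, it also proves the bound. The same argument for the negative part of $w$ shows that $s\geq0$ implies $w\geq0$, and integrating \eqref{eq.outer} gives $\int kw=\int s$. So the left side of \eqref{flux} is a positive functional of $s$, bounded by $\|s\|_{L^1}$, and it is represented by some $0\leq\varphi_j\leq1$.
\end{proof}

The number $\varphi_j(z)$ is the probability that the diffusion with generator $\A$, started at $z$, is absorbed near $\pm z_j$; compare \cite{FW}. We need its behavior at the distance where the waves decay. For $m\in\{M,2M,3M\}$ we set
\begin{align*}
h=\frac1m\,,\qquad \rho=\frac1{m\sqrt\nu}\,,\qquad y=\rho z\,,\qquad X=|y|^{-2}\,.
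\end{align*}
Then $\rho$ is comparable to $\nu^{11/2}$, and $\rho^2\leq h\leq\rho$.

\begin{prop}\label{prop.far} Let $g(y)=X^2P(X)e^{-2X}$, where $P$ is a polynomial whose degree and coefficients are bounded. Then, for $j=1,2$,
\begin{align}
&\int g(y)\varphi_j(y/\rho)\,dy=O(\rho^4)\qquad\text{if }\int g\,dy=0\,,\label{far.0}\\
&\int g(y)e^{-2i\theta}\varphi_j(y/\rho)\,dy=c_j\rho^{4i}\int g(y)|y|^{-4i}dy+o(1)\,.\label{far.2}
\end{align}
\end{prop}

\begin{proof} Suppose $\int g=0$. Then $v=X\int_X^\infty P(X')e^{-2X'}dX'$ has the same form as $g$, and $\frac12\nabla_y\cdot(yv)=g$. Rotations do not act on the radial function $v$, and $v$ is of size $e^{-c/\rho^2}$ for $|z|\leq2$. By \eqref{est.mean.3} and $Q_1=0$ we get, in the variable $y$,
\begin{align*}
\A^*v=g+h^2\Delta_yv+O_{L^1}(\rho^4)\,.
\end{align*}
We apply \eqref{flux} to $w=v$, and we obtain $\int g\varphi_j=-h^2\int(\Delta_yv)\varphi_j+O(\rho^4)$. The function $\Delta_yv$ is again of the same form and has integral zero. A second application gives $\int g\varphi_j=O(h^4+\rho^4)$, which is \eqref{far.0}.

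For \eqref{far.2}, take any sequence of admissible vorticities with $\nu\to0$, and let $\varphi$ be a weak$*$ limit of $\varphi_j$. By \eqref{flux} we have $(k-\A)\varphi_j=1_{D_j\cup D_{j+2}}$. Hence $B_*\cdot\nabla\varphi=0$ away from the vortices, and $\varphi$ is constant along almost every orbit.

Let $e_l=1$ if $l\in\{j,j+2\}$, and $e_l=0$ otherwise. Near $z_l$ we have $(k-\A)(\varphi_j-e_l)=0$. So \eqref{barrier} and the maximum principle give $|\varphi_j-e_l|\leq C\tilde\Phi_l$, and hence $|\varphi-e_l|\leq C|z-z_l|^2$. The stable manifolds of the saddles have measure zero. It follows that $\varphi$ is the indicator function of the basin of $\pm z_j$, which equals $1_{I_j}(\theta_\infty)$ for large $|z|$.

Now let $n(z)=|z|^{-2}e^{-2i(\theta-2\log|z|)}$, so that $\nabla\cdot(\kappa z\,n)=0$, and put
\begin{align*}
\mu(\sigma)=\frac1{2\pi}\int_0^{2\pi}\varphi_j(e^{\sigma+i\theta})e^{-2i(\theta-2\sigma)}d\theta\,.
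\end{align*}
For $\beta\in C_0^\infty((1,\infty))$, evaluated at $\log|z|$, we have
\begin{align*}
\A^*(\beta n)=\tfrac12\beta'n+O\big(|z|^{-4}(|\beta|+|\beta'|+|\beta''|)\big)\,,\qquad \int\varphi_j\A^*(\beta n)\,dz=0\,.
\end{align*}
Let $\beta_1,\beta_2$ be fixed test functions with integral one, and choose $\beta$ with $\beta'=\beta_1(\cdot-\sigma_1)-\beta_2(\cdot-\sigma_2)$, where $1\ll\sigma_1\leq\sigma_2$. Then
\begin{align*}
\Big|\int\beta_1(\sigma-\sigma_1)\mu\,d\sigma-\int\beta_2(\sigma-\sigma_2)\mu\,d\sigma\Big|\leq Ce^{-2\sigma_1}\,.
\end{align*}
Take $\sigma_2=\log(1/\rho)$, and let first $\nu\to0$ and then $\sigma_1\to\infty$. The first integral tends to $c_j$ by the description of $\varphi$. Therefore $\mu(\cdot+\log(1/\rho))$ converges weakly$*$ to the constant $c_j$, which proves \eqref{far.2}.
\end{proof}

\section{Linear analysis for the oscillating part}\label{sec.osc}

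At the frequencies that we use, the full linearization is invertible, and the cores need no special treatment.

\begin{prop}\label{prop.high} Let $\lambda\in\R$ with $|\lambda|\geq M$, and let $s\in L^2(2)$. Then
\begin{align*}
i\lambda\eta-\A^*\eta+K[\eta]\cdot\nabla\Ob=s
\end{align*}
has a unique solution in $H^1(2)$, and $\|\eta\|_{H^1(2)}\leq C\nu^{-1}\|s\|_{L^2(2)}$.
\end{prop}

\begin{proof} Write $\|\eta\|=\|\eta\|_{H^1(2)}$. From \eqref{energy}, \eqref{est.mean.1}, and Lemma \ref{lem.bs} we get
\begin{align*}
\nu\|\eta\|^2\leq C\|\eta\|\big(\|s\|_{L^2(2)}+\nu^{-1}\|\eta\|_{L^2(\mathcal B)}+\ep\|\eta\|\big)\,.
\end{align*}
Next we multiply the equation by $\chi^2\bar\eta$, where $\chi\in C_0^\infty$ equals $1$ on $\mathcal B$, and take the imaginary part. This gives
\begin{align*}
M\|\eta\|_{L^2(\mathcal B)}^2\leq C\big(\|s\|_{L^2(2)}^2+\nu^{-1}\|\eta\|^2\big)\,.
\end{align*}
Since $M\geq\nu^{-6}$, the two inequalities imply the bound. Existence follows from the Fredholm alternative as before, because $K$ is compact.
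\end{proof}

We denote the average in $\tau$ by $[\,\cdot\,]_\tau$. The next proposition is the main step of the paper.

\begin{prop}\label{prop.wave} There are constants $C_*\in\C\setminus\{0\}$ and $C_1>0$ with the following property. Let $N\geq6$ and $m\in\{M,2M,3M\}$, and let $\nu$ be small depending on $N$. Then there is a smooth function $W=\Re(e^{im\tau}\hat W(z))$, even in $z$ and depending continuously on $Q_0,\dots,Q_N$, such that
\begin{align}
&\langle z\rangle|K[W]|+\langle z\rangle^2|W|+\langle z\rangle^3|\nabla W|\leq\nu^{-C_1}\,,\label{wave.1}\\
&K[W]=-\nu m\sin\big(m(\theta+\tau)\big)\frac z{|z|^2}+O(|z|^{-3})\qquad\text{as }|z|\to\infty\,.\label{wave.2}
\end{align}
The residual $r_W=\partial_\tau W-\A^*W+K[W]\cdot\nabla\Ob$ satisfies
\begin{align}\label{wave.3}
\int r_W\,dz=0\,,\qquad \|r_W\|_{L^2(2)}\leq C_N\rho^{N-6}\,,
\end{align}
and for $j=1,2$ we have
\begin{align}\label{wave.4}
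-\int\big[K[W]\cdot\nabla W\big]_\tau\,\varphi_j\,dz=\nu\rho^4\big(\Re(C_*Q_*c_j\rho^{4i})+o(1)\big)\,.
\end{align}
\end{prop}

\begin{proof} {\it Construction.} Derivatives are now taken in $y$. We look for a stream function $\Psi=\nu\Re(\psi(y)e^{im(\Theta(y)+\tau)})$ with $\Theta$ real. Since $\nu m^2\rho^2=1$,
\begin{align*}
W:=-\Delta_z\Psi=\Re\big(ae^{im(\Theta+\tau)}\big)\,,\qquad a=\D\psi\,,
\end{align*}
where
\begin{align*}
\D=|\nabla\Theta|^2-ih(2\nabla\Theta\cdot\nabla+\Delta\Theta)-h^2\Delta\,.
\end{align*}
In view of \eqref{est.mean.3} we replace $\rho\,b(y/\rho)$ by
\begin{align*}
\tilde b=b_0+\sum_{n\leq N}\rho^{n+2}\frac{i\bar Q_n}{2\pi\bar y^{n+1}}\,,\qquad b_0=-\kappa y\,.
\end{align*}
With this drift, the equation $\partial_\tau W=\A^*W$ holds provided that
\begin{align}\label{wkb}
\tilde b\cdot\nabla\Theta=-1\,,\qquad (\tilde b\cdot\nabla-1+\D)a=0\,.
\end{align}

We solve \eqref{wkb} in formal power series in the independent variables $h$ and $\rho$. Let $\mathcal R$ be the algebra of polynomials in $X$ and $e^{\pm2i\theta}$. We have
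\begin{align}\label{diag}
b_0\cdot\nabla(X^le^{in\theta})=(l-in)X^le^{in\theta}\,,
\end{align}
so $b_0\cdot\nabla$ is invertible on $X\mathcal R$. The coefficients of $(\tilde b-b_0)\cdot\nabla$ map $\theta$ and $\mathcal R$ into $X\mathcal R$, because only even $n$ occur. Since $b_0\cdot\nabla\theta=-1$, the first equation has a solution $\Theta=\theta+\sum_{l\geq2}\rho^l\Theta_l$ with real $\Theta_l\in X\mathcal R$.

At order zero we have $\D=X$, and the second equation is solved by $Xe^{-X}$. All other terms of $\tilde b\cdot\nabla+\D$ map $Xe^{-X}\mathcal R$ into $X^2e^{-X}\mathcal R$. By \eqref{diag} there is a series $a=Xe^{-X}(1+\cdots)$ whose higher coefficients lie in $X\mathcal R$. Finally, $X^{-1}\D$ acts on $e^{-X}\mathcal R$ and is the identity at order zero. Inverting it gives $\psi=e^{-X}(1+\cdots)$, again with higher coefficients in $X\mathcal R$.

We truncate $\Theta$ and $\psi$ at total degree $N$, and we define $a=\D\psi$ with the truncated functions. The factor $e^{-X}$ makes $\Psi$ smooth at the origin, and $\Psi$ is even because $m$ is even. Liouville's theorem gives $K[W]=\nabla^\bot_z\Psi$, and \eqref{wave.1} and \eqref{wave.2} follow.

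The truncation leaves an error bounded by $C_Nm\rho^{N+1}X^2e^{-X/2}$. Its norm in $L^2(2)$, taken in the variable $z$, is at most $C_N\rho^{N-4}$. For $|z|\geq2$ the remainder in \eqref{est.mean.3} and the term $K[W]\cdot\nabla\Ob$ contribute $C_N\rho^{N-6}+\ep\nu^{-C}$. For $|z|\leq2$ all terms are $O(e^{-c/\rho^2})$. This proves the bound in \eqref{wave.3}. The residual is a divergence, and its flux through large circles tends to zero because the leading term of $W$ has angular mean zero. So $\int r_W=0$.

{\it The mean flux.} Let $\{v,v'\}=\partial_1v\,\partial_2v'-\partial_2v\,\partial_1v'$. The left side of \eqref{wave.4} equals $\nu\int S(y)\varphi_j(y/\rho)\,dy$, where
\begin{align*}
2S=\Re\{\psi,\bar a\}+m\{\Im(\psi\bar a),\Theta\}\,.
\end{align*}
Since $\Im(\psi\bar a)=h\nabla\cdot(|\psi|^2\nabla\Theta)+h^2\Im(\bar\psi\Delta\psi)$, the function $S$ is a polynomial in $h$ and $\rho$ with coefficients in $X^2e^{-2X}\mathcal R$. Each coefficient has integral zero, because $S$ is a sum of Jacobians of decaying fields. At $h=0$ the function $\psi$ is real, and
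\begin{align}\label{S}
2S|_{h=0}=\tfrac12\{\psi^2,|\nabla\Theta|^2\}+\{\nabla\cdot(\psi^2\nabla\Theta),\Theta\}\,.
\end{align}
This vanishes at $\rho=0$.

The first term of $\tilde b$ that is not invariant under rotations is $\rho^4i\bar Q_2/(2\pi\bar y^3)$. Hence all coefficients of $S$ of degree less than four in $\rho$ are radial. The angular mean of $S$ is of size $O(h+\rho^2)$, so by \eqref{far.0} it contributes $O((h+\rho^2)\rho^4)$. The rest of $S$ is
\begin{align*}
\rho^4\,\Re\big(Q_2\,g(y)e^{-2i\theta}\big)+O_{L^1}\big((h+\rho^2)\rho^4\big)\,,
\end{align*}
where $g$ is a fixed function of the form considered in Proposition \ref{prop.far}. Now \eqref{far.2} gives \eqref{wave.4} with $C_*=\int g|y|^{-4i}dy$. In Appendix \ref{app.const} we compute from \eqref{S} that
\begin{align}\label{Cstar}
C_*=3\cdot2^{-p-1}(p-2)(2p-5)\int_0^\infty t^{p-1}e^{-t}dt\,,\qquad p=2+2i\,.
\end{align}
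Euler's Gamma function has no zeros, and so $C_*\neq0$.
\end{proof}

\section{Construction of solutions to the nonlinear problem}\label{sec.nonlinear}

\begin{proof}[Proof of Theorem \ref{thm.periodic}] Let $W_l$ and $\rho_l=\rho_1/l$ correspond to $m=lM$. We seek a solution of the form
\begin{align*}
\Omega=\Ob+\Omega'\,,\qquad \Omega'=\sum_{l=1}^3A_lW_l+\eta\,,\qquad \eta=\sum_{n\neq0}\eta_n(z)e^{inM\tau}\,,
\end{align*}
with $\Ob$ admissible. Put $\mathcal N=K[\Omega']\cdot\nabla\Omega'$. Then \eqref{eq.Omega} is equivalent to the system
\begin{align}
\A^*\Ob&=[\mathcal N]_\tau\,,\label{sys.1}\\
\partial_\tau\eta-\A^*\eta+K[\eta]\cdot\nabla\Ob&=-\sum_lA_lr_{W_l}-\mathcal N+[\mathcal N]_\tau\,.\label{sys.2}
\end{align}

{\it The unknowns.} The points $l^{-4i}$, $l=1,2,3$, divide the unit circle into arcs of lengths $4\log2$, $4\log\frac32$, and $2\pi-4\log3$. All three are less than $\pi$, so the origin is interior to the convex hull of these points. Hence there are real affine functions $t_l(\zeta)\geq1$ on the disc $|\zeta|\leq1$ with $\sum_lt_l(\zeta)l^{-4i}=\zeta$. We set
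\begin{align*}
A_l=\ep\Big(\frac{t_l(\zeta)}{\nu\rho_l^4}\Big)^{1/2}\,.
\end{align*}
After increasing $C_1$ we may assume that $A_l\leq\ep\nu^{-C_1}$.

For $j=0,1,2$, Taylor's formula at $z_j$ reads
\begin{align*}
&B_q-\frac{i\Gamma_j}{2\pi(\bar z-\bar z_j)}+\frac{z-z_j}2\\
&\qquad=F_j-i(z-z_j)+\nabla^\bot(H_j^{(2)}+H_j^{(3)})(z-z_j)+O(|z-z_j|^3)\,,
\end{align*}
where $H_j^{(n)}$ is a homogeneous harmonic polynomial of degree $n$, and $H_0^{(3)}=0$. With Lemma \ref{lem.oseen} (ii) we define
\begin{align*}
U_j^{app}=\nabla^\bot(H_j^{(2)}+\sqrt\nu H_j^{(3)})\,,\qquad w_j^{app}=-\alpha_j^{-1}\Lambda^{-1}(U_j^{app}\cdot\nabla G)\,,
\end{align*}
and we write $w_j=w_j^{app}+\hat w_j$. The norms of $w_j^{app}$ in $H^1_G$ and of $Lw_j^{app}$ in $L^2_G$ are $O(\nu)$, and $P_0w_j^{app}=0$. The objects with $j=3,4$ are always defined by reflection.

Let $\mathcal K$ be the set of all $(q,\zeta,\hat w_0,\hat w_1,\hat w_2,\Omega_e,\eta)$ such that the $\hat w_j$ are centered, $\hat w_0,\Omega_e,\eta$ are even, all functions are real, and
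\begin{align*}
&|q-q_*|\leq\nu\,,\qquad |\zeta|\leq1\,,\qquad \|P_0\hat w_j\|_{H^1_G}\leq\nu R^2\,,\qquad \|P_\bot\hat w_j\|_{H^1_G}\leq\nu\,,\\
&\|\Omega_e\|_{H^1(2)}\leq\ep\,,\qquad \sum_{n\neq0}|n|\,\|\eta_n\|_{H^1(2)}\leq\ep\nu^{2C_1+1}\,.
\end{align*}
Each element of $\mathcal K$ defines an admissible $\Ob$. We now define a map on $\mathcal K$, and we mark its values by $\sharp$.

{\it Step 1: the cores.} Define the divergence free field $\tilde U_j$ by
\begin{align}\label{def.Uj}
b=K[\Omega_j]-\frac{z-z_j}2+F_j(q)+\sqrt\nu\,\tilde U_j(\xi_j)\,.
\end{align}
By \eqref{est.mean.1} and \eqref{est.mean.2} we have $|\tilde U_j|\leq C\nu^{-1}\langle\xi\rangle$ everywhere, and
\begin{align}\label{taylor}
\tilde U_j=U_j^{app}-i\xi+O(\nu\langle\xi\rangle^3)\qquad\text{for }|\xi|\leq2R\,.
\end{align}
We normalize the stream function of $\tilde U_j$ to vanish at $\xi=0$, and we multiply it by a radial cut-off at scale $R$. This gives a divergence free field $U_j$ that equals $\tilde U_j$ for $|\xi|\leq R$, vanishes for $|\xi|\geq2R$, and satisfies $|U_j|\leq CR$.

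The vorticity absorbed in $D_j$ enters through
\begin{align*}
g_j(\xi)=-\frac1{\alpha_j}\Big((1_{D_j}\Omega_e)(z_j+\sqrt\nu\xi)-\frac{G(\xi)}\nu\int_{D_j}\Omega_e\Big)\,.
\end{align*}
We have $\int g_j=0$ and $\|g_j\|_{L^2_G}\leq\nu^{-C}e^{R^2/800}\ep\leq\ep^{1/2}$. The equation that we want for the core is
\begin{align}\label{eq.core}
L(G+w_j)-\big(\alpha_jK[G+w_j]+U_j+p_j\big)\cdot\nabla(G+w_j)=g_j\,,
\end{align}
with the constant vector $p_j=\int\xi g_j-\int U_j(G+w_j)$. It is equivalent to $(L-\alpha_j\Lambda)\hat w_j=\mathcal N_j$, where
\begin{align*}
\mathcal N_j={}&-Lw_j^{app}+(U_j-U_j^{app})\cdot\nabla G+U_j\cdot\nabla w_j\\
&+\alpha_jK[w_j]\cdot\nabla w_j+p_j\cdot\nabla(G+w_j)+g_j\,.
\end{align*}
The choice of $p_j$ and the identity $\int K[w]w=0$ show that $\mathcal N_j$ is centered. The fields $U_j^{app}$ and $i\xi$ have mean zero against $G$, so \eqref{taylor} gives $|p_j|\leq C\nu R^3$. By symmetry, $p_0=0$.

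We have $\|P_\bot w_j\|_{H^1_G}\leq C\nu$, and the term $K[P_0w_j]\cdot\nabla P_0w_j$ vanishes. Using also \eqref{taylor} and $i\xi\cdot\nabla G=0$, we find
\begin{align*}
\|\mathcal N_j\|_{L^2_G}\leq C\nu R^3\,.
\end{align*}
The radial part is smaller. Indeed, $P_0(v\cdot\nabla w)=0$ if $v$ is divergence free and $w$ is radial, and $P_0(K[P_0w]\cdot\nabla w')=0$ for all $w,w'$. Hence
\begin{align*}
\|P_0\mathcal N_j\|_{L^2_G}\leq C\nu R\,.
\end{align*}
Let $\hat w_j^\sharp=(L-\alpha_j\Lambda)^{-1}\mathcal N_j$. Lemma \ref{lem.oseen} (i) yields
\begin{align*}
\|P_0\hat w_j^\sharp\|_{H^1_G}\leq C\nu R\leq\nu R^2\,,\qquad \|P_\bot\hat w_j^\sharp\|_{H^1_G}\leq C\nu^{7/6}R^3\leq\nu\,.
\end{align*}
By Assumption \ref{assume} (i) we can define $q^\sharp=F^{-1}(\sqrt\nu p_1,\sqrt\nu p_2)$, and we have $|q^\sharp-q_*|\leq C\nu^{3/2}R^3\leq\nu$.

{\it Step 2: the oscillating part.} By Lemma \ref{lem.bs} and \eqref{wave.1}, the Fourier coefficients of $\mathcal N$ in $\tau$ satisfy $\sum_n\langle n\rangle\|\mathcal N_{(n)}\|_{L^2(2)}\leq\ep^2\nu^{-C}$. Let $\eta^\sharp$ solve \eqref{sys.2} with the given right side, mode by mode. Proposition \ref{prop.high} and \eqref{wave.3} give
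\begin{align*}
\sum_{n\neq0}|n|\,\|\eta_n^\sharp\|_{H^1(2)}\leq C_N\nu^{-1}\big(\ep\nu^{-C_1}\rho_1^{N-6}+\ep^2\nu^{-C}\big)\leq\ep\nu^{2C_1+1}\,,
\end{align*}
if we fix $N$ large enough in terms of $C_1$.

{\it Step 3: the outer part and the amplitudes.} Let $\Omega_e^\sharp$ solve \eqref{eq.outer} with
\begin{align*}
s=-\sum_{j=0}^4\sqrt\nu\,(\tilde U_j-U_j)(\xi_j)\cdot\nabla\Omega_j-[\mathcal N]_\tau\,.
\end{align*}
The function $s$ is even, and $\int s=0$. The $j$th term of the sum is supported in $\{|\xi_j|\geq R\}$, so its norm in $L^2(2)$ is at most $\nu^{-C}e^{-R^2/9}\leq\ep^3$. Proposition \ref{prop.outer} gives $\|\Omega_e^\sharp\|_{H^1(2)}\leq\ep^2\nu^{-C}\leq\ep$.

Products of waves with different frequencies have time average zero, and the terms of $[\mathcal N]_\tau$ that contain $\eta$ are $O(\nu\ep^2)$ in $L^2(2)$. Therefore \eqref{flux} and \eqref{wave.4} give
\begin{align*}
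J_j:=\int_{D_j\cup D_{j+2}}\Omega_e^\sharp=\ep^2\big(\Re(C_*Q_*c_j\rho_1^{4i}\zeta)+o(1)\big)\,,\qquad j=1,2\,.
\end{align*}
By Assumption \ref{assume} (ii) and (iv), the map $T\zeta=(\Re(C_*Q_*c_j\rho_1^{4i}\zeta))_{j=1,2}$ is an isomorphism from $\C$ to $\R^2$, and its inverse is bounded uniformly in $\nu$. We set
\begin{align*}
\zeta^\sharp=\zeta-\ep^{-2}T^{-1}(J_1,J_2)\,.
\end{align*}
Then $\zeta^\sharp=o(1)$.

{\it Step 4: the fixed point.} We have defined a map of $\mathcal K$ into itself. The set $\mathcal K$ is convex, and it is compact and metrizable for the weak topology of the Hilbert space in which it lies.

For fixed $\nu$ the map is weakly continuous. Indeed, along a weakly convergent sequence the parameters and the moments $Q_n$ converge, and all velocities converge uniformly by Lemma \ref{lem.bs}. The weight $|n|$ controls the tails of the Fourier series. Hence all right sides converge weakly. The solutions of the linear problems are bounded, and their weak limits solve the limit problems, which are uniquely solvable. By the Schauder-Tychonoff theorem there is a fixed point.

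At the fixed point we have $J_1=J_2=0$. Since $\Omega_e$ is even and $\int k\Omega_e=\int s=0$, it follows that $\int_{D_j}\Omega_e=0$ for all $j$. We also have $F_j(q)=\sqrt\nu p_j$. Thus \eqref{def.Uj} and \eqref{eq.core} give
\begin{align*}
\A^*\Omega_j=-1_{D_j}\Omega_e-\sqrt\nu\,(\tilde U_j-U_j)(\xi_j)\cdot\nabla\Omega_j\,.
\end{align*}
Adding these identities to $\A^*\Omega_e=k\Omega_e-s$, we obtain \eqref{sys.1}. Equation \eqref{sys.2} holds by Step 2. So $\Omega$ solves \eqref{eq.Omega}, and it is smooth by parabolic regularity.

Integrating \eqref{sys.2} in $z$ gives $\int\eta_n=0$ for all $n$. Hence \eqref{far} follows from Lemma \ref{lem.bs} and \eqref{wave.2}, with $a_l=-\nu lMA_l$. We have $|a_l|\leq\ep\nu^{-C}\leq\exp(-\nu^{-1/55})$. The convergence as $\nu\to0$ is clear from \eqref{admissible}, since $\Omega'$ is of size $\ep\nu^{-C}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}] Take the configuration of Theorem \ref{thm.example} and $\nu=\pi/\Gamma$. Let $\omega$ be given by \eqref{variables} and Theorem \ref{thm.periodic}, and set
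\begin{align*}
u(t,x)=\nu^{-1}K[\omega(t/\nu)](x)\,.
\end{align*}
The vorticity of $u$ solves the vorticity equation with viscosity one, and $|u|\leq C_\Gamma(|x|+\sqrt t)^{-1}$. In \eqref{variables} we have $\arg x=\arg z+\tau$. So \eqref{far} shows that $u(t)$ converges to \eqref{data}, with $f_l=a_l/\nu$, locally uniformly outside the origin. The bounds on $M$ and $f_l$ follow.

The Duhamel formula holds between any two times $0<t_0<t$. Indeed, the difference of its two sides is divergence free, belongs to $L^4$, and has zero vorticity. By dominated convergence $e^{(t-t_0)\Delta}u(t_0)\to e^{t\Delta}u_0$ as $t_0\to0$. The $L^4$ norm of the integrand is at most $C_\Gamma(t-s)^{-3/4}s^{-1/2}$. Letting $t_0\to0$, we see that $u$ is a mild solution. So is every $u_\lambda$, because $u_0$ is scale invariant.

With $\sigma=2\log\lambda$, the identity $u_\lambda=u$ means that $\Omega(\tau+\sigma,e^{-i\sigma}z)=\Omega(\tau,z)$. Such $\sigma$ form a group. It contains $\pi\Z$, because $\Omega$ is even and $M$ is even. If it were larger, it would contain some $\sigma\in[\frac\pi3,\frac{2\pi}3]$. If this happened along a sequence $\nu\to0$, then $\sum_j\Gamma_j\delta_{z_j}$ would be invariant under a rotation by an angle in that interval. This contradicts $Q_*\neq0$. The theorem is proved.
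\end{proof}

\section{Example of expanding point vortices in $\R^2$}\label{sec.example}

In this section we prove Theorem \ref{thm.example}. The example consists of one strong vortex at the origin and two weak, narrow vortex pairs. For $q=(\ell,\vartheta,g_1,g_2)$ and small $d>0$ we write $\Gamma_j=2\pi\gamma_j$ and set
\begin{align*}
z_{1,2}=\ell\pm\frac d2e^{i\vartheta}\,,\qquad \gamma_{1,2}=\pm dg_1+d^2g_2\,,\qquad \gamma_0=\frac12-4d^2g_2\,.
\end{align*}
The number $d$ will be fixed at the end.

{\it Proof of {\rm (i)} and {\rm (ii)}.} Put $\lambda=1+\frac i2$ and $E_j=iz_j\bar F_j$. Then
\begin{align*}
E_1=\gamma_0+\frac{\gamma_1}2+\frac{2\gamma_2z_1^2}{z_1^2-z_2^2}-\lambda|z_1|^2\,,
\end{align*}
and $E_2$ is obtained by exchanging the indices $1$ and $2$. The functions $(E_1+E_2)/2$ and $(E_1-E_2)/d$ extend smoothly to $d=0$, where they equal
\begin{align*}
\tfrac12-\lambda\ell^2-g_1\ell e^{-i\vartheta}\,,\qquad -g_1+2g_2\ell e^{-i\vartheta}-2\lambda\ell\cos\vartheta\,.
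\end{align*}
Both vanish at $q=(1,\frac{3\pi}4,\frac1{\sqrt2},\frac12)$. Their gradients at this point are
\begin{align*}
\Big(-\frac{3+i}2,\ \frac{1-i}2,\ \frac{1+i}{\sqrt2},\ 0\Big)\,,\qquad \Big(\frac1{\sqrt2},\ \frac{1+2i}{\sqrt2},\ -1,\ -\sqrt2(1+i)\Big)\,.
\end{align*}
Suppose that a real vector $v$ is annihilated by both. Subtracting imaginary parts from real parts gives $v_1=v_2$, and then $v_3=0$. The first equation now gives $v_1=0$, and the second gives $v_4=0$. The implicit function theorem provides $q_*=q_*(d)$ satisfying (i). Moreover,
\begin{align*}
Q_*=8\pi d^2\big(g_1\ell e^{i\vartheta}+g_2\ell^2\big)+O(d^4)=4\pi id^2+O(d^3)\,,
\end{align*}
which proves (ii).

{\it Proof of {\rm (iii)}.} The field of the two pairs is odd. It is $O(d^2(|z\mp\ell|^{-2}+|z\mp\ell|^{-1}))$ at a distance $|z\mp\ell|\geq d$ from the nearer pair. Hence, if $C_0$ is large and $d$ is small,
\begin{align}\label{inward}
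z\cdot B_*(z)<0\qquad\text{for }z\neq0\text{ outside the discs }|z\mp\ell|\leq C_0d\,.
\end{align}

Near $\ell$ we write $z=\ell-ie^{i\vartheta}d\,\zeta$ and rescale time by $d$. The two vortices are then at $\zeta=\pm\frac i2$, and the flow of $B_*$ becomes
\begin{align}\label{local}
\zeta'=\nabla^\bot H-\frac d2\zeta\,,\qquad H=H_0+dH_1+O(d^2)\,.
\end{align}
Here
\begin{align*}
H_0=g_1\Big(\log\frac{|\zeta+i/2|}{|\zeta-i/2|}-\Im\zeta\Big)\,,
\end{align*}
and $H_1$ is the sum of $-g_2\log|\zeta^2+\frac14|$ and a quadratic form. The remainder is smooth. To identify the linear part of $H$, we average the conditions $F_1=0$ and $F_2=0$. The two vortices induce on each other the velocities $g_1\mp dg_2$, and the linear velocity fields cancel in the average. So the constant part of the velocity is $-g_1+O(d^2)$, as claimed. In particular, $H_1$ is even under $\zeta\mapsto-\zeta$.

The field $\nabla^\bot H_0=g_1\big((\bar\zeta^2+\frac14)^{-1}-1\big)$ has exactly two zeros, the hyperbolic saddles $S_\pm=\pm\frac{\sqrt3}2$. They persist for small $d$, and by \eqref{inward} there are no other zeros of $B_*$ except their mirror images. This proves (iii).

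{\it Proof of {\rm (iv)}.} We use Melnikov's method. The level set $\{H_0=0\}$ consists of the following orbits:
\begin{itemize}
\item the real axis from $+\infty$ to $S_+$;
\item an upper arc and a lower arc from $S_+$ to $S_-$;
\item the segment from $S_-$ to $S_+$;
\item the real axis from $S_-$ to $-\infty$.
\end{itemize}
The arcs and the segment bound two cells of the same area $a_0$, each containing one vortex. In the upper half plane, $H_0$ is positive inside the cell and negative outside it. The signs are opposite in the lower half plane.

Since $H_1$ is even, we can add a constant to $H$ so that $H=O(d^2)$ at both saddles of \eqref{local}. Along the orbits of \eqref{local} we have $H'=-\frac d2\zeta\cdot\nabla H$. On the real axis $\zeta\cdot\nabla H_0=0$. By Green's formula, the integral of $-\frac12\zeta\cdot\nabla H_0$ in time is $a_0$ along the upper arc and $-a_0$ along the lower arc.

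Fix a small $\delta>0$. Within distance $r$ of a saddle we have $|\nabla H|\leq C(r+d)$, so $H=O(dr+d^2)$ on its local stable and unstable manifolds. Consider an orbit that enters this neighborhood with $|H|\geq\delta d$, where $r\ll\delta$. It leaves along the branch determined by the sign of $H$, after a time $O(\log(1/d))$. Meanwhile $H$ changes by $O(dr+d^2\log(1/d))$. Consequently, up to errors $o(d)$ as $d\to0$, the value of $H$ increases by $da_0$ along the upper arc, decreases by $da_0$ along the lower arc, and is unchanged along the axis.

Now let an orbit cross the line $\Re\zeta=2$ near the axis with $H=-d\sigma$.
\begin{itemize}
\item If $\delta<\sigma<a_0-\delta$, it follows the upper arc and reaches $S_-$ with $H>0$. It then follows the segment and returns to the upper arc at a higher level of $H$. It is thus trapped in a region that contains $z_1$ and no other vortex or saddle. As in the proof of Lemma \ref{lem.lyap} there are no closed orbits, so it converges to $z_1$.
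\item If $-a_0+\delta<\sigma<-\delta$, it converges to $z_2$ in the same way.
\item If $|\sigma|>a_0+\delta$, it leaves the neighborhood of the pair downstream. The downstream direction points into the disc $|z|<\ell$, so by \eqref{inward} it never returns to either pair.
\end{itemize}
Orbits that approach the pair at a fixed distance from the axis, in the variable $\zeta$, also pass by.

The backward orbits from the part $|\sigma|\leq2a_0$ of the line move away from the pair with speed at least $c$ and go to infinity. Until they reach $|z|=2$ we have $|\nabla B_*|\leq C(1+d^2|z-\ell|^{-3})$ on them, and the time integral of this bound is uniformly bounded in $d$. A unit change of $\sigma$ corresponds to a length comparable to $d^2$ in the variable $z$. By Gronwall's inequality, $\theta_\infty$ is therefore a monotone function of $\sigma$, with a derivative comparable to $d^2$.

Modulo $\pi$, the sets $I_1$ and $I_2$ thus lie in an arc of length $O(d^2)$. Up to sets of measure $O(\delta d^2)$, they coincide with two adjacent arcs whose lengths are comparable to $d^2$. It follows that
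\begin{align*}
|\Im(c_1\bar c_2)|=\frac1{4\pi^2}\Big|\int_{I_1}\int_{I_2}\sin2(\theta-\theta')\,d\theta'd\theta\Big|\geq(c-C\delta)d^6\,.
\end{align*}
We choose first $\delta$ and then $d$ small. This proves (iv) and Theorem \ref{thm.example}. \qed

\appendix

\section{Proof of Lemma \ref{lem.bs}}\label{app.bs}

H\"older's inequality gives $\|K[v]\|_{L^\infty}\leq C(\|v\|_{L^{4/3}}+\|v\|_{L^4})$. The space $H^1(2)$ embeds compactly in $L^{4/3}\cap L^4$, so $K$ is compact. Expanding the kernel, we have for every $N$
\begin{align}\label{expand}
K[w](z)=\sum_{n<N}\frac{i}{2\pi\bar z^{n+1}}\int\bar z'^nw(z')\,dz'+\bar z^{-N}K[\bar z'^Nw](z)\,.
\end{align}
If $w\in H^1(2)$, then $\langle z\rangle^{5/4}w\in L^{4/3}\cap L^4$. Using $|z|^{1/4}\leq|z'|^{1/4}+|z-z'|^{1/4}$ and H\"older's inequality, we get $|K[\bar z'w](z)|\leq C|z|^{-1/4}\|w\|_{H^1(2)}$. Thus \eqref{expand} with $N=1$ gives the first estimate of the lemma, and \eqref{expand} with $N=3$ gives the second.

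For \eqref{est.mean.3} we apply \eqref{expand} to $\Omega_j$ with $N+2$ in place of $N$. The function $K[\bar z'^{N+2}\Omega_j]$ is bounded on $\{|z|\geq2\}$ uniformly in $\nu$, because $\Omega_j$ is bounded in $L^1$ and has a Gaussian tail of size $e^{-c/\nu}$ outside $\{|z|\leq\frac74\}$.

\section{Proof of \eqref{Cstar}}\label{app.const}

We compute the part of \eqref{S} of order $\rho^4$ that is linear in $Q_2$. All first order quantities are written in complex form, and their real parts are understood. The quadrupole in $\tilde b$ is $\nabla^\bot\big(\frac{Q_2}{4\pi}Xe^{-2i\theta}\big)$. Put
\begin{align*}
p=2+2i\,,\qquad E=\frac{Q_2}{4\pi p}X^2e^{-2i\theta}\,.
\end{align*}
Then the quadrupole acts as the operator $pE(4iX\partial_X+2\partial_\theta)$. By \eqref{diag} we have $b_0\cdot\nabla E=pE$ and $b_0\cdot\nabla(XE)=(p+1)XE$.

The first equation of \eqref{wkb} gives the correction $-2E$ of $\Theta$. Hence the correction of $|\nabla\Theta|^2$ is $8iXE$. The relative correction $a_1$ of $a=Xe^{-X}$ solves
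\begin{align*}
b_0\cdot\nabla a_1=-4ipE(1-X)-8iXE\,,
\end{align*}
so that $a_1=4iE\big(-1+\frac{p-2}{p+1}X\big)$. Since $\psi=a/|\nabla\Theta|^2$ at $h=0$, the correction of $\psi^2=e^{-2X}$ is
\begin{align*}
2e^{-2X}(a_1-8iE)=8ie^{-2X}E\Big(-3+\frac{p-2}{p+1}X\Big)\,.
\end{align*}

We use $\{v,v'\}=-2X^2(\partial_Xv\,\partial_\theta v'-\partial_\theta v\,\partial_Xv')$. The corrections of $\frac12\{\psi^2,|\nabla\Theta|^2\}$ and of $\nabla\cdot(\psi^2\nabla\Theta)$ are, respectively,
\begin{align*}
X^2e^{-2X}E\Big(-48+\frac{48p}{p+1}X\Big)\,,\qquad Xe^{-2X}E\Big(-72+\frac{48p}{p+1}X\Big)\,.
\end{align*}
Both quantities vanish at order zero. Therefore
\begin{align*}
8\pi p\,g=X^4e^{-2X}\Big(-48+\frac{48p}{p+1}X\Big)-2X^2\partial_X\Big(X^3e^{-2X}\Big(-72+\frac{48p}{p+1}X\Big)\Big)\,.
\end{align*}

Finally, $\int g|y|^{-4i}dy=\pi\int_0^\infty gX^{p-4}dX$. Let $\mathcal I=\int_0^\infty X^pe^{-2X}dX$, so that $\int_0^\infty X^{p+1}e^{-2X}dX=\frac{p+1}2\mathcal I$. Integrating the second term by parts, we find
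\begin{align*}
8p\,C_*=\big(24(p-2)+48(p-2)(p-3)\big)\mathcal I=24(p-2)(2p-5)\,\mathcal I\,.
\end{align*}
Since $\mathcal I=2^{-p-1}p\int_0^\infty t^{p-1}e^{-t}dt$, this is \eqref{Cstar}.

\end{document}
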